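\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dom}{dom}
\newcommand{\Find}{\textsc{Find1}}


\begin{document}

\title{Verifiable Search Has No Short Lists of Canonical Answers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A randomized search algorithm has list size $k$ if, on every input, it
usually outputs one of $k$ solutions that depend only on the input. We
show a total search problem on $N$ bits whose solutions can be found
and verified with $O(1)$ queries, but for which every $T$-query algorithm
has list size $\Omega(N/T^{2})$. Moreover, on some input no solution is
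output with probability above $O(T^{2}\log N/N)$. Both bounds also hold
for finding a $1$ in a string that is at least half ones, and both are
optimal up to polylogarithmic factors when $T$ is polylogarithmic.
Goldwasser, Impagliazzo, Pitassi, and Santhanam proved the case $k=1$ of
the first bound, using Huang's sensitivity theorem. Our proof uses a
Sperner-type count instead, and shows that list size $k$ forces
Nullstellensatz degree $O(kT^{2})$. It also gives a near-optimal lower
bound on the number of influential random bits, and a dense oracle set in
which efficient algorithms cannot favour any element much more than a
blind guess does.
\end{abstract}

\section{The question}

It is easy to find a $1$ in a string that is at least half ones, but two
runs of the obvious algorithm rarely find the same $1$. Goldwasser,
Impagliazzo, Pitassi, and Santhanam \cite{gips} proved that
$\Omega(\sqrt{N})$ queries are needed if the algorithm has to be
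\emph{pseudodeterministic} \cite{gg,ggr}, that is, if most runs on each
input have to give the same answer. There are two standard ways to ask for
less. Goldreich \cite{goldreich} allows a short list of answers, and
Grossman and Liu \cite{gl} allow the answer to depend on a few of the
random bits (see also \cite{dpv}). We show that neither relaxation makes
the problem easy, even with a list of size $N^{0.99}$.

We work in the following model. A \emph{partial input} is a string
$\rho\in\{0,1,*\}^{N}$. Its \emph{domain} $\dom(\rho)$ is the set of
positions that are not $*$, and its \emph{size} is $|\dom(\rho)|$. An input
or a partial input \emph{contains} $\rho$ if it agrees with $\rho$ on
$\dom(\rho)$. A \emph{search problem} is a set $W$ of partial inputs,
called \emph{witnesses}. Given $x\in\{0,1\}^{N}$, the task is to find a
witness contained in $x$. The problem is \emph{total} if every $x$ contains
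a witness. In the problem \Find{} the witnesses are the statements
$x_{j}=1$, and we are promised that $x$ is \emph{dense}, meaning that it
has at most $N/2$ zeros.

A \emph{$T$-query algorithm}, $T\geq1$, is a distribution over decision
trees of depth at most $T$. Each leaf either reports failure or outputs a
witness contained in the answers on its path. (Any algorithm takes this
form once it checks its output.) We write $p_{w}(x)$ for the probability
that the algorithm outputs $w$ on input $x$. The algorithm has \emph{list
size} $k$ if for every allowed input $x$ there is a set $L_{x}$ of at most
$k$ witnesses with $\sum_{w\in L_{x}}p_{w}(x)\geq2/3$. List size $1$ is
pseudodeterminism.

\textbf{Question}. Suppose that a search problem can be solved with
probability $2/3$ using $O(1)$ queries. Must it have an algorithm whose
number of queries and list size are both polylogarithmic in $N$? Is this
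true at least for total problems?

The lower bounds of \cite{ggr,gips} treat the canonical answer as a
function of the input and use the fact that this function has low
sensitivity. In \cite{gips} this is combined with Huang's theorem
\cite{huang} and with lower bounds on Nullstellensatz degree. Already for
list size $2$ there is no such function to work with. The difference
matters: estimating the fraction of ones within a small constant takes
$O(1)$ queries with two canonical answers, and $\Omega(N)$ queries with
one \cite{ggr,goldreich}. Lower bounds on list size are known for
estimation and learning tasks \cite{goldreich,dpvv,cmy}, but there an answer
cannot be certified by a few bits of the input. For \Find{} we know of no
earlier lower bound that rules out a polylogarithmic number of queries
with list size $2$.

We answer both parts of the question in the negative.

\section{The answer}

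Our main result is the following.

\begin{thm}
\label{thm:main}
There is a constant $c$ such that for every sufficiently large $N$ there is
a total search problem on $N$ bits with the following properties. It has
at most $64N$ witnesses, each of size $3$, and it can be solved with
probability $2/3$ using $54$ queries. For every $T$-query algorithm there
are inputs $x$ and $x'$ with
\[
\sum_{w}p_{w}(x)^{2}\leq\frac{cT^{2}}{N}
\qquad\text{and}\qquad
\max_{w}p_{w}(x')\leq\frac{cT^{2}\log N}{N}.
\]
The same two bounds hold for \Find, with $x$ and $x'$ dense.
\end{thm}

We derive this from a statement about arbitrary search problems. A
\emph{parity cover} of $W$ of \emph{width} $d$ is a family of partial
inputs of size at most $d$, each containing a witness, such that every
$x\in\{0,1\}^{N}$ contains an odd number of members of the family.

\begin{thm}
\label{thm:cover}
Let $m,d\geq1$ be integers. Suppose that a $T$-query algorithm for $W$
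satisfies
\begin{equation}
\label{eq:hyp}
\sum_{w\in W}p_{w}(y)^{m+1}>m!\left(\frac{2T^{2}}{d}\right)^{m}
\end{equation}
for every $y\in\{0,1\}^{N}$ with at most $d$ zeros. Then $W$ has a parity
cover of width $d$.
\end{thm}

The left side of \eqref{eq:hyp} is the probability that $m+1$ independent
runs on $y$ output the same witness.

The plan is as follows. Given any input $x$, we run the algorithm on a
random mixture of $x$ and $1^{N}$. We look for a mixture that uses few
positions of $x$, and in which every frequently queried position is copied
from $x$ with certainty. On such a mixture, independent runs can agree
often only on a witness contained in $x$. Which positions are frequently
queried depends on the mixture, so this is a fixed-point problem. Counting
its approximate solutions modulo $2$ gives the parity cover.

Write $[N]=\{1,\dots,N\}$. We begin by bounding the agreement on rarely
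queried positions. The idea of separating heavy from light queries, and of
looking at the first query that two runs have in common, comes from the
attacks on key agreement in \cite{ir,bm}.

\begin{lem}
\label{lem:agree}
Let $y\in\{0,1\}^{N}$ have independent random bits, and let
$H\subseteq[N]$ be a set of positions at which $y$ is not random. Suppose
that each $j\notin H$ is queried with probability at most $\theta$, over
the choice of $y$ and of the tree. Then, for every integer $m\geq1$,
\[
\E_{y}\Biggl[\;\sum_{w:\,\dom(w)\not\subseteq H}p_{w}(y)^{m+1}\Biggr]
\leq m!\,(T\theta)^{m}.
\]
\end{lem}

\begin{proof}
Run $m+1$ independently chosen trees on the same $y$. The left side is the
probability that they all output the same witness, and that this witness
has a position outside $H$. In that event all the runs query this position.

Let $U_{i}$ be the set of positions outside $H$ that are queried by at
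least one of the first $i$ runs, so that $|U_{i}|\leq iT$. Let $E_{i}$ be
the event that run $i+1$ queries a position in $U_{i}$. It is enough to
bound $\Pr[E_{1}\cap\dots\cap E_{m}]$.

Condition on the first $i$ trees and on all the answers they receive. This
determines $E_{1},\dots,E_{i-1}$ and fixes $U_{i}$ to some set $U$. The
bits in $H$ are constants, so the bits outside $U$ keep their original
joint distribution. Whether a tree ever queries a position in $U$ depends
only on the tree and on the bits outside $U$, because it reads no other
bits before its first such query. Hence the conditional probability of
$E_{i}$ equals the unconditional probability that a single run queries a
position in the fixed set $U$. This is at most $|U|\theta\leq iT\theta$.
Multiplying over $i=1,\dots,m$ gives the lemma.
\end{proof}

We now prove Theorem~\ref{thm:cover}. Put $\theta=2T/d$ and fix an
arbitrary $x\in\{0,1\}^{N}$.

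For $t\in[0,1]^{N}$, let $y^{t}$ be the random string with independent bits
\[
y_{j}^{t}=
\begin{cases}
x_{j}, & \text{with probability }t_{j},\\
1, & \text{with probability }1-t_{j}.
\end{cases}
\]
Let $q_{j}(t)$ be the probability that the algorithm queries position $j$
on $y^{t}$. We have
\begin{equation}
\label{eq:q}
\sum_{j\in[N]}q_{j}(t)\leq T
\qquad\text{and}\qquad
|q_{j}(t)-q_{j}(t')|\leq\|t-t'\|_{1}.
\end{equation}
The second inequality holds because $y^{t}$ and $y^{t'}$ can be coupled so
that they differ with probability at most $\|t-t'\|_{1}$.

Choose an integer $M\geq2N/\theta$. Take the standard (Freudenthal)
triangulation of $[0,1]^{N}$ with vertex set $\{0,1/M,\dots,1\}^{N}$. We
use only that each simplex lies in a cube of side $1/M$, and that the
triangulation restricts to a triangulation of every face of $[0,1]^{N}$.
For $S\subseteq[N]$, consider the face
\[
F_{S}=\{t\in[0,1]^{N}\mid t_{j}=0\text{ for all }j\notin S\}.
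\]

The \emph{label} of a vertex $t$ is the least $j\in[N]$ such that
$t_{j}<1$ and $q_{j}(t)>\theta$. If there is no such $j$, the label is $0$.
The labels on $F_{S}$ depend on $x$ only through $x|_{S}$, the partial
input that agrees with $x$ and has domain $S$.

\begin{claim}
\label{claim:zero}
If $|S|\leq d$ and some vertex of $F_{S}$ has label $0$, then $x|_{S}$
contains a witness.
\end{claim}

\begin{proof}
Let $t$ be this vertex and let $H=\{j\mid t_{j}=1\}\subseteq S$. The string
$y^{t}$ always equals $x$ on $H$, and $q_{j}(t)\leq\theta$ for every
$j\notin H$. By Lemma~\ref{lem:agree}, some value $y$ that $y^{t}$ takes
with positive probability satisfies
\[
\sum_{w:\,\dom(w)\not\subseteq H}p_{w}(y)^{m+1}
\leq m!\left(\frac{2T^{2}}{d}\right)^{m}.
\]
All zeros of $y$ lie in $S$, so \eqref{eq:hyp} applies to $y$. It follows
that $p_{w}(y)>0$ for some witness $w$ with $\dom(w)\subseteq H$. This
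witness is contained in $y$, and $y$ equals $x$ on $H$.
\end{proof}

\begin{claim}
\label{claim:few}
The vertices of any simplex carry fewer than $d$ distinct nonzero labels.
\end{claim}

\begin{proof}
Let $t$ be a vertex of the simplex. If some vertex $t'$ of the simplex has
label $j\neq0$, then by \eqref{eq:q}
\[
q_{j}(t)\geq q_{j}(t')-\frac{N}{M}>\frac{\theta}{2}=\frac{T}{d}.
\]
Since $\sum_{j}q_{j}(t)\leq T$, this holds for fewer than $d$ values of $j$.
\end{proof}

For $S\subseteq[N]$ and $i\in\{0,1,\dots,N\}\setminus S$, let $a(S,i)$ be
the number of $|S|$-dimensional simplices in $F_{S}$ whose set of labels is
exactly $S\cup\{i\}$. The next claim is the counting argument of Sperner's
lemma, run over faces of all dimensions as in the variable-dimension method
of van der Laan and Talman \cite{lt}.

\begin{claim}
\label{claim:odd}
The number $\sum_{|S|\leq d}a(S,0)$ is odd.
\end{claim}

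\begin{proof}
Let $S\neq\emptyset$. Call an $(|S|-1)$-dimensional simplex in $F_{S}$ a
\emph{door} if its set of labels is exactly $S$. We count modulo $2$ the
pairs consisting of an $|S|$-dimensional simplex in $F_{S}$ and a door that
is one of its facets.

An $|S|$-dimensional simplex has one door if its set of labels is
$S\cup\{i\}$ for some $i\notin S$. It has two doors if its set of labels is
$S$, and otherwise it has none.

A door belongs to one such simplex if it lies in the boundary of $F_{S}$,
and to two otherwise. A door in the boundary lies in exactly one facet of
$F_{S}$, given by $t_{j}=0$ or $t_{j}=1$ for some $j\in S$. The facet
$t_{j}=1$ has no doors, because none of its vertices has label $j$. The
facet $t_{j}=0$ is $F_{S\setminus\{j\}}$, and it has
$a(S\setminus\{j\},j)$ doors. Thus
\[
a(S,0)+\sum_{i\in[N]\setminus S}a(S,i)
\equiv\sum_{j\in S}a(S\setminus\{j\},j)\pmod2.
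\]
For $S=\emptyset$ the face $F_{S}$ is a single vertex, so the left side
equals $1$.

Add these relations over all $S$ with $|S|\leq d$. Each term $a(S,i)$ with
$i\neq0$ and $|S|<d$ occurs once on the left, in the relation for $S$, and
once on the right, in the relation for $S\cup\{i\}$. These terms cancel.
Each term with $i\neq0$ and $|S|=d$ is zero by Claim~\ref{claim:few}. What
remains is $\sum_{|S|\leq d}a(S,0)\equiv1\pmod2$.
\end{proof}

Now let $x$ vary. The number $a(S,0)$ is determined by $x|_{S}$. Take the
family of all partial inputs $x|_{S}$ with $|S|\leq d$ for which this number
is odd. Every member contains a witness by Claim~\ref{claim:zero}, and every
input contains an odd number of members by Claim~\ref{claim:odd}. This
proves Theorem~\ref{thm:cover}.

To get Theorem~\ref{thm:main} we need easy problems that have no narrow
parity cover. As in \cite{gips}, we use random formulas. The passage from
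parity arguments to Nullstellensatz refutations goes back to \cite{bceip}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $64N$ clauses independently and uniformly among the clauses on three
distinct variables. For each clause, let the assignment to its three
variables that falsifies it be a witness.

A fixed input falsifies $8N$ clauses in expectation. By the Chernoff bound
it falsifies fewer than $4N$ clauses with probability at most $e^{-N}$. So,
with probability $1-o(1)$, every input falsifies at least $1/16$ of the
clauses. The problem is then total, and reading $18$ random clauses solves
it with probability at least $1-(15/16)^{18}>2/3$.

Alekhnovich and Razborov \cite{ar} proved the following, over every field.
For a random $3$-CNF with $N$ variables and a fixed constant number of
clauses per variable, with probability $1-o(1)$ every polynomial calculus
refutation has degree $\Omega(N)$. In particular this holds for
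Nullstellensatz refutations over $\mathbb{F}_{2}$.

A parity cover of width $d$ is such a refutation of degree at most $d$.
Indeed, the indicator of a partial input $\rho$ is a product of
$|\dom(\rho)|$ factors of the form $x_{j}$ or $1+x_{j}$. If $\rho$ contains
a witness, this product is a multiple of the polynomial of the
corresponding clause. The sum of the products over the cover is multilinear
and equals $1$ on $\{0,1\}^{N}$, so it is the polynomial $1$.

We can therefore fix the formula so that the problem is total, is solvable
with $54$ queries, and has no parity cover of width $d$, for some integer
$d\leq N$ with $d=\Omega(N)$. The problem \Find{} has no parity cover at
all, since $0^{N}$ contains no witness. For \Find{} we take
$d=\lfloor N/2\rfloor$.

In both cases Theorem~\ref{thm:cover} gives, for every $m\geq1$, an input
$y$ with at most $d$ zeros such that
\[
\sum_{w}p_{w}(y)^{m+1}\leq m!\left(\frac{2T^{2}}{d}\right)^{m}
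\leq\varepsilon^{m},
\qquad\text{where }\varepsilon=\frac{2mT^{2}}{d}.
\]
The choice $m=1$ gives the first bound. For the second, take
$m=\lceil\ln N\rceil$. Since $\varepsilon\geq1/N$,
\[
\max_{w}p_{w}(y)\leq\varepsilon\cdot\varepsilon^{-1/(m+1)}
\leq\varepsilon N^{1/(m+1)}\leq e\varepsilon
=O\left(\frac{T^{2}\log N}{N}\right).\qedhere
\]
\end{proof}

For \Find{} the second bound cannot go below $\Omega(T/N)$ when $T\leq N$.
Split the input into $\lceil N/T\rceil$ blocks of size at most $T$, read a
random block, and output its first $1$. Thus Theorem~\ref{thm:main} is tight
up to a factor $O(T\log N)$.

\section{The consequences}

We first answer the question of Section 1. An algorithm with list size $k$
has $\sum_{w}p_{w}(x)^{2}\geq4/(9k)$ on every allowed input, by the
Cauchy--Schwarz inequality.

\begin{cor}
\label{cor:list}
Every $T$-query algorithm with list size $k$ for \Find, or for the total
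problem of Theorem~\ref{thm:main}, satisfies $k=\Omega(N/T^{2})$.
\end{cor}

Both problems have only $O(N)$ witnesses. So with $N^{o(1)}$ queries one
cannot improve on the list of all witnesses by more than a factor
$N^{o(1)}$. For $k=1$ we recover the classical $\Omega(\sqrt{N})$ bound of
\cite{gips} without the sensitivity theorem.

Taking $m=1$ and $d=5kT^{2}$ in Theorem~\ref{thm:cover} turns any
Nullstellensatz lower bound over $\mathbb{F}_{2}$ into a lower bound on
list size.

\begin{cor}
If a falsified clause of an unsatisfiable CNF can be found by a $T$-query
algorithm with list size $k$, then the CNF has a Nullstellensatz refutation
over $\mathbb{F}_{2}$ of degree at most $5kT^{2}$.
\end{cor}

Following Grossman and Liu \cite{gl}, say that an algorithm has $s$
\emph{influential bits} if, on every allowed input, for at least half of the
values of its first $s$ random bits some witness is output with probability
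at least $2/3$ over the remaining randomness. They showed that in the
setting of logarithmic space very few influential bits always suffice. Two
independent runs of an algorithm with $s$ influential bits output the same
witness with probability at least $\frac{1}{2}\cdot2^{-s}\cdot\frac{4}{9}$,
so Theorem~\ref{thm:main} applies.

\begin{cor}
Every $T$-query algorithm with $s$ influential bits for either problem
satisfies $s\geq\log_{2}N-2\log_{2}T-O(1)$.
\end{cor}

When $N$ is a power of two, querying one random position solves \Find{}
with $\log_{2}N$ influential bits. So an efficient algorithm needs almost as
many influential bits as it takes to write down the answer.

The next corollary concerns the task of constructing an $n$-bit element of
a dense set, given only a membership test.

\begin{cor}
There is an oracle $A$, containing at least half of the strings of each
length, with the following property. For every probabilistic
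polynomial-time oracle machine $P$ there are infinitely many $n$ such that
\[
\max_{u\in A\cap\{0,1\}^{n}}\Pr\left[P^{A}(1^{n})=u\right]
\leq\frac{n^{O(1)}}{2^{n}}.
\]
\end{cor}

\begin{proof}
List the clocked polynomial-time machines so that each occurs infinitely
often, and start with all strings in $A$. For the next machine $P$, choose a
large $n$ that exceeds every earlier choice and the length of every string
that an earlier machine could query on its chosen input. With the other
lengths held fixed, running $P(1^{n})$ and checking its output is an
algorithm for \Find{} with $N=2^{n}$ and $T=n^{O(1)}$. Define $A$ on strings
of length $n$ to be the input $x'$ of Theorem~\ref{thm:main}. Later steps do
not affect this computation.
\end{proof}

We have not determined the correct dependence on $T$. In particular, we do
not decide whether pseudodeterministic algorithms for \Find{} need a nearly
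linear number of queries. We close by noting that for $k=1$ the exponent in
Corollary~\ref{cor:list} is not optimal. This needs no new technique. It
comes from the degree argument of \cite{gips}, with Huang's theorem replaced
by a recent theorem of Kothari \cite{kothari}: a Boolean function on $n$
variables with real degree $n$ has bounded-error randomized query
complexity $\Omega(n^{0.5148})$.

\begin{prop}
Every algorithm for \Find{} with list size $1$ makes $\Omega(N^{0.5148})$
queries.
\end{prop}

\begin{proof}
Let $d=\lfloor N/2\rfloor$. For $|Z|\leq d$, let $f_{i}(Z)$ be $1$ if
position $i$ is the canonical answer on the input whose set of zeros is $Z$,
and $0$ otherwise. For $|S|\leq d$, put
$c_{i}(S)=\sum_{Z\subseteq S}(-1)^{|S\setminus Z|}f_{i}(Z)$.

Since $\sum_{i}f_{i}=1$, the sum $\sum_{i}c_{i}(S)$ is $1$ for
$S=\emptyset$ and $0$ otherwise. Since $f_{i}(Z)=0$ when $i\in Z$, we have
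$c_{i}(S\cup\{i\})=-c_{i}(S)$ whenever $i\notin S$ and $|S|<d$. Hence
\[
1=\sum_{|S|\leq d}\;\sum_{i\in[N]}c_{i}(S)
=\sum_{|S|=d}\;\sum_{i\notin S}c_{i}(S),
\]
and $c_{i}(S)\neq0$ for some $i$ and some $S$ of size $d$. The restriction
of $f_{i}$ to the subsets of $S$ is then a Boolean function on $d$ variables
with degree $d$. The algorithm computes it with error at most $1/3$, so
Kothari's theorem applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ar}
M.~Alekhnovich and A.~A. Razborov.
Lower bounds for polynomial calculus: non-binomial case.
\emph{Proceedings of the Steklov Institute of Mathematics}, 242:18--35, 2003.

\bibitem{bm}
B.~Barak and M.~Mahmoody-Ghidary.
Merkle puzzles are optimal: an $O(n^{2})$-query attack on any key exchange
from a random oracle.
In \emph{CRYPTO}, 2009.

\bibitem{bceip}
P.~Beame, S.~Cook, J.~Edmonds, R.~Impagliazzo, and T.~Pitassi.
The relative complexity of NP search problems.
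\emph{Journal of Computer and System Sciences}, 57(1):3--19, 1998.

\bibitem{cmy}
Z.~Chase, S.~Moran, and A.~Yehudayoff.
Stability and replicability in learning.
In \emph{FOCS}, 2023.

\bibitem{dpvv}
P.~Dixon, A.~Pavan, J.~Vander Woude, and N.~V. Vinodchandran.
List and certificate complexities in replicable learning.
In \emph{NeurIPS}, 2023.

\bibitem{dpv}
P.~Dixon, A.~Pavan, and N.~V. Vinodchandran.
Complete problems for multi-pseudodeterministic computations.
In \emph{ITCS}, 2021.

\bibitem{gg}
E.~Gat and S.~Goldwasser.
Probabilistic search algorithms with unique answers and their cryptographic
applications.
ECCC TR11-136, 2011.

\bibitem{goldreich}
O.~Goldreich.
Multi-pseudodeterministic algorithms.
ECCC TR19-012, 2019.

\bibitem{ggr}
O.~Goldreich, S.~Goldwasser, and D.~Ron.
On the possibilities and limitations of pseudodeterministic algorithms.
In \emph{ITCS}, 2013.

\bibitem{gips}
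S.~Goldwasser, R.~Impagliazzo, T.~Pitassi, and R.~Santhanam.
On the pseudo-deterministic query complexity of NP search problems.
In \emph{CCC}, 2021.

\bibitem{gl}
O.~Grossman and Y.~P. Liu.
Reproducibility and pseudo-determinism in log-space.
In \emph{SODA}, 2019.

\bibitem{huang}
H.~Huang.
Induced subgraphs of hypercubes and a proof of the Sensitivity Conjecture.
\emph{Annals of Mathematics}, 190(3):949--955, 2019.

\bibitem{ir}
R.~Impagliazzo and S.~Rudich.
Limits on the provable consequences of one-way permutations.
In \emph{STOC}, 1989.

\bibitem{kothari}
R.~Kothari.
Deterministic vs.\ randomized query complexity.
arXiv:2612.04325, 2026.

\bibitem{lt}
G.~van der Laan and A.~J.~J. Talman.
A restart algorithm for computing fixed points without an extra dimension.
\emph{Mathematical Programming}, 17:74--84, 1979.

\end{thebibliography}

\end{document}
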